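\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qbar}{{\bar{\QQ}}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\hhat}{\hat h}
\newcommand{\oa}{\mathrm{oa}}
\newcommand{\e}{\epsilon}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Multiples of Points on Moving Subvarieties]
{Height Estimates for Multiples of Points on Moving Subvarieties of
Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

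\begin{abstract}
Let $X$ and $V$ be subvarieties of an abelian variety over $\Qbar$
with $\operatorname{codim}V\ge\dim X$. We prove that if $n$ is large,
then the nonanomalous points $x\in X$ with $nx\in V$ satisfy
$\hhat(x)\ll 1+h(V)/n^2$, uniformly in $n$ and in $V$ of bounded
degree. For constant abelian varieties this answers a question of
Amoroso, Masser, and Zannier, and it does so for $X$ of any dimension.
We also prove an equidistribution theorem for nongeneric points on
products. As applications, we obtain finiteness when
$\operatorname{codim}V>\dim X$, and we determine the heights and the
distribution of Galois orbits when $\operatorname{codim}V=\dim X$. In
both cases $V$ may vary with the point.
\end{abstract}

\maketitle

\section*{Introduction}

A theorem of Beukers~\cite{Beu} says that the algebraic solutions of
the equations $t^n+(1-t)^n=1$ with $n\ge2$ form a set of bounded
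height. Amoroso, Masser, and Zannier~\cite{AMZ} extended this to the
points $x$ of any curve $X$ in a torus for which $x^n$ lies in a given
subvariety $V$ not containing $[n]X$. Their main estimate allows $V$
to move. If $V$ is a hyperplane, $n$ is large, and no subsum vanishes,
then
\begin{equation}\label{eqn:amz}
  h(x)\ll 1+h(V)/n.
\end{equation}
In~\cite[\S2.3]{AMZ} they ask for analogues on abelian varieties, both
constant and varying in a pencil. Their method, which rests on
Wronskians, also requires $X$ to be a curve. The bounded height
theorem of Habegger~\cite{Hab} gives no information here, because
$X\times V$ is in general covered by anomalous subvarieties.

In this paper we treat constant abelian varieties, with no restriction
on the dimension of $X$. Let $K\subset\Qbar\subset\CC$ be a number
field, which for convenience we take to be totally complex. Let $A/K$
be an abelian variety of dimension $g$, embedded in projective space
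by a symmetric very ample line bundle $L$, and let $\hhat$ be the
associated N\'eron--Tate height. Subvarieties are closed, irreducible,
and defined over $\Qbar$, and $h(V)$ is the Weil height of the Chow
form of $V$.

We fix a subvariety $X\subset A$ of dimension $p\ge1$ defined over
$K$. A subvariety $Y\subset X$ is \emph{anomalous} if it lies in a
translate of an abelian subvariety $B$ with
\[
  \dim Y>\max\{0,\;p+\dim B-g\},
\]
and $X^\oa$ denotes the set of algebraic points of $X$ that lie on no
anomalous subvariety. For example, $X^\oa=X(\Qbar)$ if $A$ is
geometrically simple, or if $X$ is a curve contained in no translate
of a proper abelian subvariety.

\begin{theorem}\label{thm:height}
For every $\delta\ge1$ there are constants $C$ and $\e>0$ with the
following property. Let $n\ge C$ be an integer, and let $V\subset A$
be a subvariety with $\dim V\le g-p$ and $\deg V\le\delta$. If
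$x\in X^\oa$ satisfies $nx\in V$, or more generally if
$\hhat(nx-y)\le\e n^2\hhat(x)$ for some $y\in V(\Qbar)$, then
\[
  \hhat(x)\le C\left(1+\frac{h(V)}{n^2}\right).
\]
\end{theorem}

Letting $V$ run through the fibers of a rational map turns this
analogue of~\eqref{eqn:amz} into a lower bound for heights.

\begin{corollary}\label{cor:map}
Let $\varphi:A\dashrightarrow\PP^m$ be a rational map over $\Qbar$
whose image has dimension at least $p$. There are a nonempty Zariski
open set $U\subset A$ and constants $C_1>0$, $C_2$, and $C_3$ such that
\[
  h\bigl(\varphi(nx)\bigr)\ge C_1\hhat(nx)-C_2n^2
\]
for all $n\ge C_3$ and all $x\in X^\oa$ with $nx\in U$.
\end{corollary}

For a single generically finite rational map, an estimate of this
shape holds on a Zariski open set by Silverman~\cite{Sil}. The content
of the corollary is its uniformity in $n$. For homomorphisms
$\varphi$, such uniformity is part of~\cite{Hab}.

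We next look more closely at the points of bounded height. When the
codimension of $V$ exceeds $p$, there are only finitely many of them,
even if $V$ ranges over an infinite family.

\begin{theorem}\label{thm:finite}
For every $\delta\ge1$ there are constants $C$ and $\e>0$ such that
only finitely many $x\in X^\oa$ with $\hhat(x)\le\delta$ have the
following property. There are an integer $n\ge C$, a subvariety $V$
with $\dim V<g-p$ and $\deg V\le\delta$ that is defined over an
extension of $K$ of degree at most $\delta$, and a point
$y\in V(\Qbar)$, such that $\hhat(nx-y)\le\e n^2$.
\end{theorem}

In complementary dimension, we show that the individual Galois orbits
in $X\cap[n]^{-1}V$ behave as intersection theory predicts for the
whole intersection. Let $\omega_V$ be the translation invariant form
on $A(\CC)$ that is Poincar\'e dual to $V$. Let $L_1$ and $M_n$ be the
pull-backs of $L$ to $A\times A$ by $(x,y)\mapsto x$ and
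$(x,y)\mapsto nx-y$, with their canonical metrics. We write geometric
intersection numbers in round brackets and arithmetic ones in angle
brackets. A sequence in $X$ is \emph{generic} if each proper closed
subset contains only finitely many of its terms.

\begin{theorem}\label{thm:equi}
Let $V_1,V_2,\ldots$ be subvarieties of dimension $g-p$, defined over
$K$ and having the same homology class. Let $n_i\to\infty$, and let
$x_i\in X^\oa$ be a generic sequence of bounded height with
$n_ix_i\in V_i$. Then the orbits $\Gal(\Qbar/K)x_i$ are
equidistributed in $X(\CC)$ for the measure
$\omega_{V_1}|_X/(X\cdot V_1)$, and
\[
  \hhat(x_i)-
  \frac{\langle M_{n_i}^g\cdot L_1\cdot(X\times V_i)\rangle}
       {\bigl(M_{n_i}^g\cdot(X\times V_i)\bigr)}
  \longrightarrow0.
\]
\end{theorem}

By Theorem~\ref{thm:height}, the assumption of bounded height is
automatic when $h(V_i)=O(n_i^2)$.

The case of two fixed curves is the subject of a question of A.~Levin.
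Bays and Habegger~\cite{BH} treated a curve $X=V$ in a torus by means
of R\'emond's generalized Vojta inequality~\cite{Rem}, and pairs of
curves in abelian varieties are studied by Barroero, Dill, and
K\"uhne~\cite{BDK} and by Smith~\cite{Smi}. For fixed $V$ and $y=nx$,
Theorem~\ref{thm:finite} is an instance of the Zilber--Pink
conjecture, whose proof for abelian varieties has been announced
in~\cite{OAI}. By passing to fibered powers, that conjecture should
also yield the case $y=nx$ with moving $V$. We do not use it, and it
does not address Theorems~\ref{thm:height} and~\ref{thm:equi} in
complementary dimension, where the intersections are not unlikely.

The proofs follow the method of Vojta~\cite{Voj} and
Faltings~\cite{Fal}, with the arithmetic form of Siu's inequality
supplying the auxiliary section. The main step is
Proposition~\ref{prop:key}. It is a relative of the inequalities of
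R\'emond~\cite{Rem} and Dill~\cite{Dil}, but its error term is an
arbitrarily small multiple of the heights involved, including the
heights of the varieties. This makes it useful for points of bounded
height, where we combine it with the variational principle of Szpiro,
Ullmo, and Zhang~\cite{SUZ}. We do not settle the question
of~\cite{AMZ} for nonisotrivial pencils; see
Question~\ref{qu:pencil}.

\section{Heights and adelic line bundles}\label{section:prelim}

We use the adelic line bundles of Zhang~\cite{Zha95}, written
additively and with rational coefficients. Heights and arithmetic
intersection numbers are absolute, and $w_v=[F_v:\QQ_v]/[F:\QQ]$ is
the weight of a place $v$ of a number field $F$. Symmetric line
bundles on abelian varieties are rigidified and carry their canonical
metrics. These metrics are compatible with sums and with pull-back by
homomorphisms, they have translation invariant curvature, and they are
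nef for ample bundles. A section is \emph{small} if its norm is at
most $1$ everywhere, at every place.

We write $[c]$ for the trivial bundle with constant archimedean
metrics and height function $c$. It is nef if $c\ge0$. Let
$K\subset F\subset\Qbar$ be a number field, and let $v_0$ be its place
given by the inclusion in $\CC$. For a smooth real function $f$, we
write $\Ocal(f)$ for the trivial bundle with $\|1\|=e^{-f}$ at $v_0$
and the trivial metric elsewhere. Its height at $z$ is $w_{v_0}$ times
the average of $f$ over $\Gal(\Qbar/F)z$.

We need two standard facts about a subvariety $Y\subset A$ of
dimension $d$ and degree at most $\delta$; see~\cite{BGS,Phi}. The
constant $C$ depends only on $A$, its embedding, and $\delta$.
\begin{itemize}
\item[(H1)] We have
$0\le\langle L^{d+1}\cdot Y\rangle\le C\bigl(1+h(Y)\bigr)$.
\item[(H2)] Suppose that $Y$ is defined over $F$, and intersect it
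with the zero locus of some forms over $F$ of degree at most $\delta$
and height at most $t$. Then every component has degree at most $C$
and height at most $C(1+h(Y)+t)$, and it is defined over an extension
of $F$ of degree at most $C$.
\end{itemize}

Our two main tools are the following.

\begin{theorem}\label{thm:yuan}
\textup{(Yuan \cite[Theorem~2.2]{Yua}, \cite[Theorem~5.2.2]{YZ})}
Let $P$ and $Q$ be nef adelic line bundles on a projective variety $Y$
of dimension $d$ over a number field. If
\[
  \langle P^{d+1}\cdot Y\rangle>(d+1)\langle P^d\cdot Q\cdot Y\rangle,
\]
then some positive multiple of $P-Q$ has a nonzero small section.
\end{theorem}

Let $\Psi\ne0$ be a form of multidegree $(d_1,\ldots,d_m)$ on
$\PP^{p_1}\times\cdots\times\PP^{p_m}$. Its \emph{index} at a point is
the least value of $\sum|\alpha_j|/d_j$ over the multi-indices
$(\alpha_1,\ldots,\alpha_m)$ of its nonzero Taylor coefficients.

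\begin{theorem}\label{thm:product}
\textup{(Faltings's product theorem \cite{Fal,Eve})}
Given $p_1,\ldots,p_m\ge1$ and $\theta>0$, there is a constant $C$
with the following property. Suppose that $\Psi$ is defined over a
number field $F$, that $d_j/d_{j+1}\ge C$ for all $j<m$, and that
$\Psi$ has index greater than $\theta$ at an algebraic point
$(\xi_1,\ldots,\xi_m)$. Then for some $j$ there is a nonzero form $R$
on $\PP^{p_j}$, defined over $F$, with
\[
  R(\xi_j)=0,\qquad \deg R\le C,\qquad
  d_jh(R)\le C\bigl(d_1+\cdots+d_m+h(\Psi)\bigr).
\]
\end{theorem}

For $m\ge2$, the Corollary in~\cite{Eve} gives a proper subvariety
through some $\xi_j$ that satisfies such bounds and has a bounded
number of conjugates over $F$. One obtains $R$ by specializing the
product of their Chow forms. For $m=1$, multiply a high power of
$\Psi$ by a coordinate on an additional factor $\PP^1$, and choose
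$\xi_2$ of degree greater than $C$ over $F$.

\section{A height inequality on unbalanced products}
\label{section:key}

Let $m\ge2$, and let $G=G_1\times\cdots\times G_m$ be a product of
abelian varieties over $K$, embedded by symmetric very ample line
bundles $L_j$. We also write $L_j$ for the pull-back to $G$, and we
put $H=\sum L_j$. Given positive integers $a_1\ge\cdots\ge a_m$ and a
symmetric bundle $N$ on $G$, let
\[
  N^a=([a_1]\times\cdots\times[a_m])^*N,
  \qquad\text{so that}\quad H^a=\sum a_j^2L_j.
\]
For a product $Y=Y_1\times\cdots\times Y_m$ of subvarieties of
dimensions $p_j$, and for a point $z=(z_1,\ldots,z_m)$, we set
\begin{gather*}
  d=\sum p_j,\qquad \nu=\prod a_j^{2p_j},\\
  T=T(Y)=1+\sum\frac{a_j^2}{a_1^2}\,h(Y_j),\qquad
  S=a_1^2T+\sum a_j^2\hhat(z_j).
\end{gather*}
Since $c_1(N)$ is translation invariant, there is an equality of top
degree forms
\begin{equation}\label{eqn:scale}
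  c_1(N^a)^d|_Y=\nu\,c_1(N)^d|_Y.
\end{equation}
Put $\Theta=H^a+[a_1^2T]$, and suppose that $\deg Y_j\le\delta$ for
all $j$. Expanding and using~(H1) gives
$\langle\Theta^{d+1}\cdot Y\rangle\ll\nu a_1^2T$. Intersection numbers
of nef bundles are nonnegative. So if $P_0,\ldots,P_d$ and
$b\Theta-P_0,\ldots,b\Theta-P_d$ are all nef, then
\begin{equation}\label{eqn:mixed}
  0\le\langle P_0\cdots P_d\cdot Y\rangle\le C(b,\delta)\,\nu a_1^2T.
\end{equation}

\begin{definition}
Suppose that the $Y_j$ are defined over $F$. A \emph{$C$-reduction} of
$Y$ is a product of subvarieties $Y'=\prod Y_j'\subsetneq Y$, defined
over an extension of $F$ of degree at most $C$, such that
$\deg Y_j'\le C$ for all $j$ and $T(Y')\le CT(Y)$.
\end{definition}

\begin{proposition}\label{prop:key}
Fix a symmetric $\QQ$-line bundle $N$ on $G$, a smooth function $f$ on
$G_1(\CC)$, and numbers $\delta\ge1$ and $\eta>0$. There is a constant
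$C$ with the following property. Let $Y_j\subset G_j$ be subvarieties
of degree at most $\delta$ defined over a number field $F\supset K$,
let $a_j/a_{j+1}\ge C$ for all $j<m$, and let $|c|\le\delta T$.
Suppose that a positive multiple of
\[
  \Ncal=N^a+a_1^2\bigl(\Ocal(f)+[c]\bigr)
\]
has a nonzero small section on $Y$. Then every $z\in Y(\Qbar)$ either
lies in a $C$-reduction of $Y$ or satisfies
\[
  h_\Ncal(z)\ge-\eta S.
\]
\end{proposition}

\begin{proof}
After scaling we may assume that $N$ is a line bundle. Let $s\ne0$ be
a small section of $k\Ncal$ on $Y$. The letter $v$ runs over the
places of $F(z)$. Implied constants depend only on the embedded
varieties $G_j$ and on $N$, $f$, and $\delta$.

\smallskip\noindent
\emph{Step 1. Local coordinates.}
Fix $j$ with $p_j\ge1$, and let $X_0,X_1,\ldots$ be the projective
coordinates on $G_j$. The Chow form $\Phi$ of $Y_j$ does not vanish at
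some tuple $\ell=(\ell_0,\ldots,\ell_{p_j})$ of linear forms with
bounded integer coefficients. These forms define a finite surjective
map $\pi_j:Y_j\to\PP^{p_j}$ of degree $\deg Y_j$. The form
\[
  \Phi(Z\ell_0-W_0X_i,\ldots,Z\ell_{p_j}-W_{p_j}X_i)/\Phi(\ell)
\]
in the variables $W$ and $Z$ is monic in $Z$, and it vanishes on $Y_j$
when we substitute $(W,Z)=(\ell,X_i)$. Let $R_i(W,Z)$ be an
irreducible factor over $F$ with the same two properties. Its degree
is bounded, and $h(R_i)\ll1+h(Y_j)$. Since the $R_i$ are monic, we
have
\begin{equation}\label{eqn:proj}
  \sum_vw_v\log\sup_{Y_j(\CC_v)}
  \frac{\max_i|X_i|_v}{\max_i|\ell_i|_v}\ll1+h(Y_j).
\end{equation}

The form $\ell_0\prod_i(\partial_ZR_i)(\ell,X_i)$ is not identically
zero on $Y_j$, because the $R_i$ are irreducible. If it vanishes at
$z_j$, then $z$ lies in a $C$-reduction by~(H2). We may therefore
assume that it does not. Let $u_j$ be the tuple of functions
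$\ell_i/\ell_0-(\ell_i/\ell_0)(z_j)$ for $1\le i\le p_j$. After
dividing by the value of $\partial_ZR_i$, we can write the equation
for $\zeta=X_i/\ell_0-(X_i/\ell_0)(z_j)$ as
\[
  \zeta=\sum_{(\alpha,l)\ne(0,0),(0,1)}
  \gamma_{\alpha l}\,u_j^\alpha\zeta^l,
\]
where the sum has bounded length and the affine height of
$(\gamma_{\alpha l})$ is $\ll1+h(Y_j)+\hhat(z_j)$. Hence $\zeta$ is a
power series in $u_j$. It follows that $Y_j$ is smooth at $z_j$ with
local parameters $u_j$.

The coefficient of $u_j^\alpha$ in $\zeta$ is a polynomial of degree
less than $2|\alpha|$ in the $\gamma$'s with nonnegative integer
coefficients. The sum of these coefficients is at most
$O(1)^{|\alpha|}$, as one sees by applying the implicit function
theorem with every $\gamma$ equal to $1$. We draw the following
conclusion. Given radii $0<\rho_v\le1$, almost all equal to $1$, there
are radii $0<r_{j,v}\le\rho_v$ such that the inverse of $u_j$ is
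analytic on the open polydisc of radius $r_{j,v}$, takes its values at
chordal distance less than $\rho_v$ from $z_j$, and
\begin{equation}\label{eqn:radii}
  \sum_vw_v\log(\rho_v/r_{j,v})\ll1+h(Y_j)+\hhat(z_j).
\end{equation}

\smallskip\noindent
\emph{Step 2. Local frames.}
Let $\mathcal B_v\subset G(\CC_v)$ be the product of the open balls of
radius $\rho_v$ about the $z_j$. We take $\rho_v=\rho$ at the infinite
places, where $\rho$ is small and will be fixed in Step~3. We claim
that the finite $\rho_v$ can be chosen, depending only on $G$, $N$,
and the place of $K$ below $v$, so that $\Ncal$ has an analytic frame
$e_v$ on $\mathcal B_v$ with
\begin{equation}\label{eqn:osc}
  \sum_vw_vo_v\ll a_1^2\rho+1,\qquad\text{where}\quad
  o_v=\sup_{\mathcal B_v}\log\|e_v\|-\inf_{\mathcal B_v}\log\|e_v\|.
\end{equation}

For the finite places, write $N$ as a difference of two very ample
bundles. The canonical metric differs from the quotient of the two
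maximum metrics by a bounded factor, which is $1$ for almost all $v$.
Suppose that a set is sent into a single residue class by each of the
two embeddings. Then a suitable quotient of two coordinates is a frame
on this set, of norm $1$ for the quotient metric.

We can find a product $U_v=\prod U_{j,v}$ of open subgroups whose
cosets are sets of this kind, and then a radius $\rho_v$ such that
$\mathcal B_v$ lies in a coset of $U_v$ for every $z$. For almost all
$v$, take the kernel of reduction and $\rho_v=1$. At the remaining
places, use the facts that open subgroups form a basis of
neighborhoods of $0$ and that morphisms of projective varieties are
Lipschitz for the chordal distance. The map $\prod[a_j]$ sends cosets
of $U_v$ into cosets of $U_v$. Pulling back the frames, we see that
the finite places contribute $O(1)$ to~\eqref{eqn:osc}.

At an infinite place, the pull-back of $N$ to $\Lie G$ by any
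translate of the exponential map has a holomorphic frame $e$ for which
$-\log\|e\|$ is a fixed Hermitian form. The points of $\mathcal B_v$
are of the form $z+\exp(\tau)$ with $|\tau|\ll\rho$. Thus $N^a$
contributes $O(a_1^2\rho^2)$ to $o_v$, and $a_1^2f$ contributes
$O(a_1^2\rho)$. This proves~\eqref{eqn:osc}.

\smallskip\noindent
\emph{Step 3. The case of small index.}
Expand $s$ at $z$ in the parameters $u_j$, using an algebraic local
frame. Choose a nonzero coefficient whose multi-index
$(\alpha_1,\ldots,\alpha_m)$ makes
\[
  \theta=\sum\frac{|\alpha_j|}{ka_j^2}
\]
as small as possible. By minimality, this coefficient defines a
nonzero element $\sigma$ of the fiber of $k\Ncal$ at $z$ that does not
depend on the frame. Cauchy's inequality for $s/e_v^k$ gives
\[
  \log\|\sigma\|_v\le ko_v+\sum_j|\alpha_j|\log(1/r_{j,v}).
\]
We sum over $v$ and use~\eqref{eqn:radii}, \eqref{eqn:osc}, and
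$|\alpha_j|\le k\theta a_j^2$ to obtain
\[
  -h_\Ncal(z)=\frac1k\sum_vw_v\log\|\sigma\|_v
  \le C'\Bigl(\theta\bigl(1+\log(1/\rho)\bigr)S+a_1^2\rho+1\Bigr).
\]
Recall that $S\ge a_1^2\ge C^2$. We fix $\rho$ with
$C'\rho\le\eta/3$, then fix $\theta_0>0$ with
$C'\theta_0(1+\log(1/\rho))\le\eta/3$, and require $C^2\ge3C'/\eta$.
If $\theta\le\theta_0$, it follows that $h_\Ncal(z)\ge-\eta S$.

\smallskip\noindent
\emph{Step 4. The case of large index.}
Suppose that $\theta>\theta_0$. We pass to projective spaces by taking
a norm, as is usual in this method; compare~\cite{Fal}
and~\cite[\S6]{Lev}. Factors $Y_j$ that are points may be ignored.

Fix an integer $b\ge1$ and finitely many sections that generate
$bH-N$. The pull-back $s_0$ of one of them by $\prod[a_j]$ is nonzero
at $z$. Then $s'=ss_0^k$ is a nonzero section of $kb\sum a_j^2L_j$ on
$Y$. This bundle is the pull-back of $\Ocal(kba_1^2,\ldots,kba_m^2)$
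by $\pi=\prod\pi_j$, and we give it the pull-back $\|\cdot\|_\pi$ of
the maximum metrics. The canonical and maximum metrics on each $L_j$
differ by bounded factors, almost all equal to $1$. So the smallness
of $s$ and~\eqref{eqn:proj} give
\[
  \sum_vw_v\log\sup\|s'\|_{\pi,v}\le O(ka_1^2T).
\]

Let $D=\deg\pi\le\delta^m$, and let $\Psi$ be the norm of $s'$ under
$\pi$. It is a nonzero form over $F$ with degrees $d_j=Dkba_j^2$. Its
value at a general point is the product of the values of $s'$ on the
fiber, and its coefficients are bounded by its supremum on the unit
polydisc. Hence $h(\Psi)\ll ka_1^2T$. The characteristic polynomial of
$s'$ shows that $s'$ divides $\pi^*\Psi$ in the local ring at $z$.
Therefore the index of $\Psi$ at $\pi(z)$ is at least $\theta/(Db)$,
which exceeds $\theta_0/(\delta^mb)$.

For $C$ large, Theorem~\ref{thm:product} now gives an index $j$ and a
nonzero form $R$ over $F$ that vanishes at $\pi_j(z_j)$, where
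$\deg R$ and $a_j^2h(R)/(a_1^2T)$ are bounded in terms of the fixed
data. We replace $Y_j$ by a component through $z_j$ of the zero locus
of $\pi_j^*R$. By~(H2), this gives a $C$-reduction containing $z$.
\end{proof}

\section{A uniform height estimate for multiples}
\label{section:height}

We first check that the subtraction map is generically finite on the
products that we will meet. We identify all tangent spaces of $A$ with
$\Lie A$. Recall that the tangent spaces of a subvariety $Y$, taken at
any Zariski dense set of smooth points, span the Lie algebra of the
abelian subvariety generated by $Y-Y$. The following argument is of a
standard kind; compare Debarre~\cite{Deb}.

\begin{lemma}\label{lemma:sum}
Let $Y_1\subset X$ be a subvariety that meets $X^\oa$, and let
$Y_2\subset A$ be a subvariety of dimension at most $g-p$. Then
\[
  \dim(Y_1-Y_2)=\dim Y_1+\dim Y_2.
\]
\end{lemma}

\begin{proof}
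We begin by showing that the formula holds for any two subvarieties of
any abelian variety, provided that $W=Y_1-Y_2$ has finite stabilizer.
If it fails, then for each smooth point $w\in W(\CC)$, the set
$Y_1\cap(Y_2+w)$ has a component $Z$ of positive dimension. For
$x\in Z$, the variety $Z-(x-w)$ lies in $W$ and passes through $w$, so
$T_xZ\subset T_wW$. Thus $T_wW$ contains the Lie algebra of a nonzero
abelian subvariety. There are only countably many abelian
subvarieties, so one of them occurs for a Zariski dense set of $w$. It
is then tangent to $W$ at every smooth point and stabilizes $W$, a
contradiction.

In general, let $B$ be the identity component of the stabilizer of
$W$, let $q:A\to A/B$ be the quotient, and put
$e_j=\dim Y_j-\dim q(Y_j)$. By what we have just shown,
\[
  \dim W=\dim B+\dim q(Y_1)+\dim q(Y_2),
\]
so it is enough to prove that $e_1+e_2\le\dim B$. This is clear if
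$e_1=0$. Otherwise, choose a point of $Y_1\cap X^\oa$. A component
through this point of the fiber of $q|_{Y_1}$ has dimension at least
$e_1$ and is not anomalous. Hence $e_1\le p+\dim B-g$, while
$e_2\le g-p$.
\end{proof}

We now use the notation of Section~\ref{section:key} with
\[
  G=A\times A,\qquad a=(n,1),\qquad M=(x-y)^*L.
\]
Thus $M^a=M_n$ and $T=1+h(Y_1)+h(Y_2)/n^2$.

\begin{proof}[Proof of Theorem~$\ref{thm:height}$]
We prove the following statement by induction on $d$. For every
$\delta$ there are $C$ and $\e>0$ such that, whenever $Y_1\subset X$
and $Y_2\subset A$ have degree at most $\delta$, with
$\dim Y_2\le g-p$ and $\dim Y_1+\dim Y_2\le d$, the conditions
\[
  n\ge C,\quad x\in Y_1\cap X^\oa,\quad y\in Y_2(\Qbar),\quad
  \hhat(nx-y)\le\e n^2\hhat(x)
\]
imply that $\hhat(x)\le CT$. The theorem is the case $Y_1=X$ and
$Y_2=V$. The statement is clear when $Y_1$ is a point, and in
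particular for $d=0$.

Suppose that $Y=Y_1\times Y_2$ has dimension $d\ge1$. For a rational
number $0<\e_1\le1$, consider the nef bundles
\[
  P=M^a+[n^2T]\qquad\text{and}\qquad Q=\e_1H^a.
\]
Lemma~\ref{lemma:sum} says that $(M^d\cdot Y)\ge1$,
so~\eqref{eqn:scale} gives
\[
  \langle P^{d+1}\cdot Y\rangle\ge(d+1)\nu n^2T.
\]
Since $2H-M=(x+y)^*L$ is nef, we can use~\eqref{eqn:mixed} to get
$\langle P^d\cdot Q\cdot Y\rangle\ll\e_1\nu n^2T$. We can therefore
fix $\e_1$, depending only on $A$, $L$, and $\delta$, so that
Theorem~\ref{thm:yuan} applies. It shows that a multiple of
\[
  \Ncal=(M-\e_1H)^a+[n^2T]
\]
has a nonzero small section on $Y$.

We apply Proposition~\ref{prop:key} to $z=(x,y)$ with $f=0$ and
$\eta=\e_1/20$. If $z$ lies in a reduction of $Y$, we conclude by the
induction hypothesis, used with a larger value of $\delta$. Otherwise,
we may assume that $\e\le\e_1/4$, so that $\hhat(y)\le4n^2\hhat(x)$.
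Then
\[
  -\frac{\e_1}{20}\,n^2\bigl(T+5\hhat(x)\bigr)
  \le h_\Ncal(z)
  \le\frac{\e_1}4n^2\hhat(x)-\e_1n^2\hhat(x)+n^2T,
\]
and hence $\hhat(x)\le4T/\e_1$.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor:map}$]
Write $\varphi=[\varphi_0,\ldots,\varphi_m]$ with forms $\varphi_i$.
Let $U$ be a nonempty open set on which the $\varphi_i$ have no common
zero and the fibers of $\varphi$ have dimension at most $g-p$. Suppose
that $nx\in U$, and put $\xi=\varphi(nx)$. Let $V$ be a component
through $nx$ of the locus $\xi_i\varphi_j=\xi_j\varphi_i$ in $A$. Then
$\dim V\le g-p$. By~(H2), its degree is bounded and
$h(V)\ll1+h(\xi)$. Now apply Theorem~\ref{thm:height}.
\end{proof}

\section{Equidistribution on unbalanced products}
\label{section:equi}

We return to a general product $G=G_1\times\cdots\times G_m$. The
usual equidistribution theorems~\cite{SUZ,Yua} concern a generic
sequence on a fixed polarized variety. Here the variety and the
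polarization both move, and we only assume that each coordinate of the
point avoids the subvarieties of its own factor that have bounded
complexity.

\begin{definition}
Consider a sequence of quadruples $(F,Y,a,z)$ as in
Section~\ref{section:key}, where the factors of $Y$ are defined over
$F$ and $z\in Y(\Qbar)$. The sequence is \emph{bounded} if every ratio
$a_j/a_{j+1}$ tends to infinity, while $[F:K]$, the degrees of the
$Y_j$, and $S/a_1^2$ stay bounded. A bounded sequence is
\emph{minimal} if, for every $C$, there are only finitely many terms
for which $z$ lies in a $C$-reduction of $Y$.
\end{definition}

Passing to $C$-reductions preserves boundedness and lowers the
dimension. So every bounded sequence can be made minimal by taking a
subsequence, shrinking the $Y_j$, and enlarging $F$.

\begin{proposition}\label{prop:equi}
Let $M$ be a nonnegative rational combination of pull-backs of
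symmetric ample bundles by homomorphisms on $G$. Suppose that along a
minimal sequence we have
\[
  (M^d\cdot Y)>0\qquad\text{and}\qquad h_{M^a}(z)=o(a_1^2).
\]
Let $E$ be either $L_1$ or $\Ocal(f)$, where $f$ is a fixed smooth
function on $G_1(\CC)$. Then
\[
  h_E(z)-\frac{\langle(M^a)^d\cdot E\cdot Y\rangle}
              {\bigl((M^a)^d\cdot Y\bigr)}\longrightarrow0.
\]
In particular, the average of $f$ over $\Gal(\Qbar/F)z_1$ is
$\int f\,d\mu+o(1)$, where $\mu$ is the push-forward to $G_1(\CC)$ of
the probability measure proportional to $c_1(M)^d|_Y$.
\end{proposition}

\begin{proof}
It suffices to prove that the lower limit is nonnegative, provided
that we also allow $E=-L_1$. Let $\beta$ be the quotient of
intersection numbers in the statement. The number $(M^d\cdot Y)$ has
bounded denominator, so it is bounded away from $0$. Also $T$ is
bounded, and $bH-M$ is nef for large $b$. Hence $\beta$ is bounded,
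by~\eqref{eqn:scale} and~\eqref{eqn:mixed}.

Fix $0<\gamma<1$. For a large constant $b$, the bundles
\[
  E_1=bL_1+E+[b]\qquad\text{and}\qquad E_2=bL_1+[b+\beta-\gamma]
\]
are nef, and so are $3b\Theta-a_1^2E_1$ and $3b\Theta-a_1^2E_2$. For
$E=\Ocal(f)$, this holds because the curvature of $L_1$ is strictly
positive on $G_1(\CC)$. For rational $0<\e<1$, put
\[
  P=M^a+\e a_1^2E_1\qquad\text{and}\qquad Q=\e a_1^2E_2.
\]
By the definition of $\beta$, we have
$\langle(M^a)^d\cdot(E_1-E_2)\cdot Y\rangle=\gamma\nu(M^d\cdot Y)$. We
expand in powers of $\e$. The constant term is nonnegative, and the
terms of order at least two are bounded by~\eqref{eqn:mixed}. Thus
\begin{multline*}
  \langle P^{d+1}\cdot Y\rangle-(d+1)\langle P^d\cdot Q\cdot Y\rangle\\
  \ge\nu a_1^2\bigl((d+1)\e\gamma(M^d\cdot Y)-O(\e^2)\bigr).
\end{multline*}
We fix $\e$ so small that this is positive for all terms of the
sequence. By Theorem~\ref{thm:yuan}, a multiple of
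\[
  \Ncal=M^a+\e a_1^2\bigl(E-[\beta-\gamma]\bigr)
\]
has a nonzero small section on $Y$.

This bundle has the form required in Proposition~\ref{prop:key}, with
a fixed symmetric bundle and a fixed function. The sequence is
minimal, so for each $\eta>0$ we have $h_\Ncal(z)\ge-\eta S$ for all
but finitely many terms. We divide by $\e a_1^2$ and use
$S=O(a_1^2)$ and $h_{M^a}(z)=o(a_1^2)$. Letting $\eta\to0$, we find
that
\[
  \liminf\bigl(h_E(z)-\beta\bigr)\ge-\gamma.
\]
Since $\gamma$ was arbitrary, this proves the first assertion. The
second follows from~\eqref{eqn:scale}, because $w_{v_0}=2/[F:\QQ]$ is
bounded away from $0$.
\end{proof}

\section{Applications to moving subvarieties}
\label{section:moving}

Theorems~\ref{thm:finite} and~\ref{thm:equi} place no restriction on
the height of $V$. The next lemma explains why none is needed.

\begin{lemma}\label{lemma:envelope}
Let $V\subset A$ have degree at most $\delta$ and be defined over an
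extension of $K$ of degree at most $\delta$. Then every
$y\in V(\Qbar)$ lies on a subvariety $V'$ of a $K$-conjugate of $V$
such that
\[
  \deg V'\le C\qquad\text{and}\qquad
  h(V')\le C\bigl(1+\hhat(y)\bigr),
\]
and such that $V'$ is defined over an extension of $K$ of degree at
most $C$. Here $C$ depends only on $A$, its embedding, and $\delta$.
\end{lemma}

\begin{proof}
We may assume that $\delta$ is an integer. The union of the conjugates
of $V$ is the zero set of some forms over $K$ of degree $\delta^2$. It
therefore contains the zero set of the space $I$ of all such forms
that vanish at $y$. The space $I\otimes\Qbar$ is defined by evaluation
at the conjugates of $y$, and these linear equations have height
$\ll1+\hhat(y)$. By Cramer's rule, the reduced echelon basis of $I$
also has height $\ll1+\hhat(y)$. Let $V'$ be a component through $y$
of its zero set, and apply~(H2).
\end{proof}

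As in the proofs of the Bogomolov conjecture by Ullmo~\cite{Ull} and
Zhang~\cite{Zha98}, we will compute one limit measure in more than one
way. Only the projection of that measure to the first factor is
available to us, so we compare the members of a one-parameter family
of polarizations.

\begin{proof}[Proof of Theorem~$\ref{thm:finite}$]
Suppose that the theorem is false. Then there are distinct points
$x_i\in X^\oa$ of bounded height, integers $n_i\to\infty$, and points
$y_i$ on subvarieties $V_i$ as in the statement, with
\[
  \hhat(n_ix_i-y_i)=o(n_i^2).
\]
In particular $\hhat(y_i)=O(n_i^2)$, so by Lemma~\ref{lemma:envelope}
we may assume that $h(V_i)=O(n_i^2)$. The products $X\times V_i$, the
weights $(n_i,1)$, and the points $(x_i,y_i)$ then form a bounded
sequence over suitable fields $F_i$. We make this sequence minimal.

The first factors have bounded degree and height, and they are defined
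over fields of bounded degree. By Northcott's theorem we may assume
that they are all equal to one subvariety $Z\subset X$. Then
$\dim Z\ge1$, and minimality implies that $(x_i)$ is generic in $Z$.
We keep the name $V_i$ for the second factors. Their degrees are
bounded, so we may assume that they all have the dimension and the
homology class of $V=V_1$. Put
\[
  e=\dim Z+\dim V<\dim Z+g-p.
\]
Let $B$ be the abelian subvariety generated by $Z-Z$. Since $Z$ meets
$X^\oa$, it is not anomalous, and therefore
\begin{equation}\label{eqn:dimB}
  \dim B\ge\dim Z+g-p>e.
\end{equation}
We will prove the opposite inequality.

For each $i$ we choose $j=j(i)>i$ so that $n_j/n_i\to\infty$ and the
sequence $(x_i,x_j)$ is generic in $Z\times Z$. To do this, list the
proper closed subsets of $Z\times Z$ over $\Qbar$, and take $j$ so
large that $(x_i,x_j)$ avoids those of the first $i$ subsets that do
not contain $\{x_i\}\times Z$. Consider, over $F_iF_j$, the data
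\begin{gather*}
  G=A^2\times A\times A,\qquad Y=(Z\times Z)\times V_i\times V_j,\\
  a=(n_in_j,\,n_j,\,n_i),\qquad z=\bigl((x_i,x_j),y_i,y_j\bigr).
\end{gather*}
Here $T=1+h(Z\times Z)+h(V_i)/n_i^2+h(V_j)/n_j^2$, and the sequence is
bounded. It is also minimal. Indeed, the $C$-reductions that shrink
the first factor involve only finitely many subvarieties of
$Z\times Z$, and these are eventually avoided. A $C$-reduction through
$z$ that shrinks $V_i$ or $V_j$ gives an $O(C)$-reduction for a term
of the original minimal sequence.

Write the points of $G$ as $((x,x'),y,y')$, and let $u=x-y$ and
$u'=x'-y'$. For rational $0\le t<1$, define
\[
  M(t)=(1-t)\bigl(u^*L+{u'}^*L\bigr)+t\,(u-u')^*L.
\]
Lemma~\ref{lemma:sum} gives $(M(0)^{2e}\cdot Y)>0$. Since
$M(t)-(1-t)M(0)$ is nef, we also have $(M(t)^{2e}\cdot Y)>0$. Moreover,
\[
  h_{M(t)^a}(z)\ll
  n_j^2\hhat(n_ix_i-y_i)+n_i^2\hhat(n_jx_j-y_j)=o(a_1^2).
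\]
So Proposition~\ref{prop:equi} applies to every $M(t)$. Let $\mu_t$ be
the resulting measure on $Z(\CC)^2$. Its density is obtained by
integrating translation invariant forms over $V_i\times V_j$. Hence
$\mu_t$ does not depend on $i$, and it may be computed using
$V\times V$. The Galois orbits in the proposition do not depend on
$t$, and we conclude that
\begin{equation}\label{eqn:mut}
  \mu_t=\mu_0\qquad\text{for all rational $0\le t<1$.}
\end{equation}

We now compute these measures. Give $\Lie A(\CC)$ the Hermitian inner
product defined by $c_1(L)$. Let $\lambda$ be the probability measure
on $(Z\times V)(\CC)$ proportional to $u^*c_1(L)^e$, and let $\mu$ be
its image on $Z(\CC)$. For $\lambda$-almost every $(x,y)$, the space
$T_xZ+T_yV$ has dimension $e$. Let $\Pi(x,y)$ be the orthogonal
projection onto it.

The curvature of $M(t)$ corresponds to the Hermitian form
\[
  |u|^2+|u'|^2-2t\operatorname{Re}\langle u,u'\rangle.
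\]
Choose orthonormal bases of $T_xZ+T_yV$ and $T_{x'}Z+T_{y'}V$, and let
$\Gamma$ be the matrix of inner products between them. The determinant
of the form in these bases is
\[
  \det\begin{pmatrix}I&-t\Gamma\\-t\Gamma^*&I\end{pmatrix}
  =\det\bigl(I-t^2\,\Pi(x,y)\Pi(x',y')\bigr).
\]
Thus the volume form of $M(t)$ is a constant multiple of this function
times $\lambda\times\lambda$. By~\eqref{eqn:mut}, the conditional
expectation of this function given $(x,x')$ is constant almost
everywhere. The same is then true for each of its coefficients as a
polynomial in $t^2$. Let $\bar\Pi(x)$ be the conditional expectation
of $\Pi(x,y)$ given $x$. The coefficient of $t^2$ shows that
\[
  \Tr\bigl(\bar\Pi(x)\bar\Pi(x')\bigr)
  \quad\text{is constant $(\mu\times\mu)$-almost everywhere.}
\]

Put $\Pi_0=\int\bar\Pi\,d\mu$ and $\Delta(x)=\bar\Pi(x)-\Pi_0$. We
regard these as vectors in the Euclidean space of Hermitian operators.
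Integrating in each variable, we see that
$\Tr(\Delta(x)\Delta(x'))=0$ almost everywhere. Hence
\[
  \left\|\int\Delta\otimes\Delta\,d\mu\right\|^2
  =\iint\bigl(\Tr(\Delta(x)\Delta(x'))\bigr)^2\,d\mu(x)\,d\mu(x')=0.
\]
Contracting the tensor gives $\int\|\Delta\|^2d\mu=0$. So
$\bar\Pi(x)=\Pi_0$ for $\mu$-almost every $x$.

Every $\Pi(x,y)$ is the identity on $T_xZ$, and hence so is
$\bar\Pi(x)$. Proper subvarieties of $Z$ have $\mu$-measure zero, so
$\Pi_0$ is the identity on $T_xZ$ for a Zariski dense set of $x$. It
is therefore the identity on $\Lie B$. But $\Pi_0$ is positive
semidefinite of trace $e$. Thus $\dim B\le e$,
contradicting~\eqref{eqn:dimB}.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:equi}$]
Apply Lemma~\ref{lemma:envelope} to the point $y_i=n_ix_i$. By
Theorem~\ref{thm:finite}, the resulting subvariety $V_i'\subset V_i$
is equal to $V_i$ for all large $i$. Hence $h(V_i)=O(n_i^2)$, and the
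quadruples
\[
  \bigl(K,\;X\times V_i,\;(n_i,1),\;(x_i,y_i)\bigr)
\]
form a bounded sequence. This sequence is minimal. Reductions that
shrink $X$ are eventually excluded by Northcott's theorem and the
genericity of $(x_i)$, and those that shrink $V_i$ are eventually
excluded by Theorem~\ref{thm:finite}.

By Lemma~\ref{lemma:sum}, we may apply Proposition~\ref{prop:equi}
with $M=(x-y)^*L$. The choice $E=L_1$ gives the formula for
$\hhat(x_i)$. The limit measure is proportional to the restriction to
$X$ of the form on $A(\CC)$ obtained by integrating $(x-y)^*c_1(L)^g$
over $y\in V_i$. This form is a multiple of the average of the
translates of the current of integration over $V_i$, so it is a
multiple of $\omega_{V_i}=\omega_{V_1}$.
\end{proof}

\begin{question}\label{qu:pencil}
Let $\mathcal A\to\mathcal C$ be a nonisotrivial abelian scheme over a
curve, with geometrically simple generic fiber. Let $\sigma$ be a
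nontorsion section, and let $\mathcal V\subset\mathcal A$ be a
hypersurface, all defined over $\Qbar$. Do the parameters $t$ with
$n\sigma(t)\in\mathcal V$ have height bounded independently of $n$ for
large $n$? This is the other half of the question in~\cite{AMZ}. Our
proof does not apply, since it compares $nx$ and $y$ in one abelian
variety while $x$ and $y$ vary independently.
\end{question}

\end{document}
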